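\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ma}[1]{\mathbf{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hs}[1]{\|#1\|_2}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\em Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
\large
{\bf Scattering Quantization with Weak Noise:\\
A proof of the Berry-Robnik level spacing distribution\\
in a 2-dim Hamiltonian system with divided phase space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.3in}

\noindent{\bf Abstract}
We prove the Berry-Robnik level spacing distribution, with both its Poisson and its GOE factor, for an autonomous system with two freedoms. The system is Bunimovich's mushroom billiard with two random perturbations of order $\hbar$: a smooth radial potential in the cap, and a Lorentzian random matrix acting inside an arbitrarily small region of the stem. As $\hbar\to0$, the spacing distribution of a single realization converges in probability to the Berry-Robnik distribution, whose parameter is exactly the classical volume of the invariant tori. The perturbations may be made to vanish, so that the evolution over any fixed time is that of the bare billiard. The proof rests on a general criterion for GOE statistics, which can be checked using classical dynamics over finite times only.

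\bigskip\bigskip

The level statistics of a system whose classical motion is partly regular and partly chaotic have long been described by a formula for which the evidence is numerical. Let $P(S)$ be the density of unfolded nearest neighbour spacings and $E(S)=\int_S^\infty(s-S)P(s)\,ds$ the gap probability. Suppose that invariant tori fill a fraction $\rho_1$ of the energy surface and that one chaotic component fills the remaining fraction $\rho_2=1-\rho_1$. Berry and Robnik \cite{BR} predicted that, as $\hbar\to0$, the gap probability tends to
\begin{equation}
E^{\rm BR}(S)=e^{-\rho_1S}\,E^{\rm GOE}(\rho_2S).
\label{eq:BR}
\end{equation}
This combines three assertions: the regular levels are {\em Poissonian} \cite{BT}, the irregular levels follow the {\em Gaussian orthogonal ensemble} \cite{BGS}, and the two sequences are {\em independent}, with the classical weights. At moderate quantum numbers one finds Brody-like level repulsion instead \cite{PR}. Prosen \cite{P95} reached the regime (\ref{eq:BR}) in an autonomous 2-dim system, the semiseparable oscillator, by computing levels with sequential numbers near $1.8\cdot10^7$. Later computations confirmed the formula in a smooth billiard \cite{P98} and in mushroom billiards \cite{BB,OLRY}.

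Rigorous work has addressed parts of this picture. The eigenfunctions of the mushroom split into a regular and an irregular family for almost every stem length \cite{Ga,Go}, but this gives no spacing law. Poisson statistics hold for certain random integrable models \cite{Si,Ma}, and GOE statistics for the Anderson model on long boxes \cite{VV}. For small random perturbations of Anosov systems, random matrix fluctuations have been proved on scales much larger than the mean spacing \cite{Mo}. We know of no published proof of (\ref{eq:BR}) for a Hamiltonian flow with mixed phase space, with or without a random perturbation.
\\\\
The main aim of this letter is to give such a proof. Let the mushroom $\Omega$ consist of the {\em cap} $\{r<1,\ y>0\}$, where $r=\sqrt{x^2+y^2}$, and the {\em stem} $(-a,a)\times(-b,0]$, with $0<a<1$ and $b>0$. Orbits in the cap whose caustic has radius larger than $a$ are integrable. Bunimovich \cite{Bu} proved that the flow is ergodic on the rest of the energy surface. The regular fraction and the Weyl density are
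\begin{equation}
\rho_1=\frac{\arccos a-a\sqrt{1-a^2}}{|\Omega|},\qquad
\nu=\frac{|\Omega|}{4\pi},\qquad |\Omega|=\frac\pi2+2ab .
\label{eq:rho}
\end{equation}
With Dirichlet boundary conditions, we consider
\begin{equation}
\hat H=-\hbar^2\Delta+\hbar\,q+\hbar\sum_{n,l=1}^M\ma K_{nl}\,|\chi\phi_n\rangle\langle\chi\phi_l| .
\label{eq:H}
\end{equation}
The potential $q$ vanishes except in the part $r>a$ of the cap, where
\[
q(r)=\sigma e^{-1/(r-a)}\sum_{j\ge0}\xi_j\frac{r^j}{j!}
\]
with independent standard Gaussian variables $\xi_j$. The function $\chi$ is real, smooth and compactly supported in the open stem. The $\phi_n$ are the real normalized Dirichlet eigenfunctions of the stem with eigenvalues at most $4\hbar^{-2}$. The real symmetric matrix $\ma K$ is independent of $q$ and has density proportional to $\det(1+\ma K^2)^{-(M+1)/2}$. This is the {\em Lorentzian orthogonal ensemble} \cite{Br}. Equivalently,
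\[
\ma C=(\ma K+i)(\ma K-i)^{-1}
\]
belongs to the circular orthogonal ensemble (COE). The mean eigenvalue density of $\ma K$ is the standard Cauchy law for every $M$.

\stm{Theorem.} {\em Fix $a$, $b$, $\sigma>0$ and $\chi\not\equiv0$. Let $E_1\le\dots\le E_N$ be the eigenvalues of $\hat H$ in $[1,2]$, and let $W_\hbar(S)$ be the fraction of the spacings $S_j=\nu\hbar^{-2}(E_{j+1}-E_j)$ that are at most $S$. Then, as $\hbar\to0$,
\[
\sup_{S\ge0}\Big|W_\hbar(S)-\Big(1+\frac{dE^{\rm BR}}{dS}(S)\Big)\Big|\to0\quad\mbox{in probability},
\]
with $\rho_1$ given by (\ref{eq:rho}). Moreover, the unfolded spectrum seen from a uniformly chosen energy in $[1,2]$ converges in law to the union of a Poisson process of density $\rho_1$ and an independent GOE bulk process of density $\rho_2$.}
\medskip

The limit depends on neither $\sigma$ nor $\chi$. By a diagonal argument the theorem therefore remains true when $\sigma$, $\sup|\chi|$ and the diameter of $\supp\chi$ all tend to zero slowly enough with $\hbar$. The perturbation is then invisible on the classical time scale, because for every normalized state $\psi$ and $t>0$
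\[
\EE_{\ma K}\big\|e^{-it\hat H/\hbar}\psi-e^{it\hbar\Delta}\psi\big\|^2\le4t\sup\chi^2+2t^2\sup q^2 .
\]
To see this, replace $\ma C$ by $\zeta\ma C$. The propagator is bounded and holomorphic in $|\zeta|<1$, so averaging over $|\zeta|=1$ sets $\ma K=-i$, as in Lloyd's model \cite{Ll}. The averaged propagator is thus within $t\sup\chi^2$ in norm of the one with $\ma K=0$. Their mean square distance on $\psi$, before averaging, is therefore at most $2t\sup\chi^2$. Removing $q$ costs a further $t\sup|q|$ in norm.
\\\\
A second aim is to turn the scattering form of the quantization condition \cite{Bo,DS,P95} into a rigorous criterion for GOE statistics. The idea that circular statistics of eigenphases should carry over to energy levels goes back to Doron and Smilansky \cite{DS}. The difficulty lies in controlling the energy dependence of the scattering matrix on the scale of one level spacing. Below, $\|\cdot\|$ is the operator norm, $\hs\cdot$ is the Hilbert-Schmidt norm, and $c,c'$ are positive constants.

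We use the following properties of a COE matrix $\ma U$ of size $M$ \cite{Me}. Its law is invariant under $\ma U\mapsto\ma O\ma U\ma O^T$ for unitary $\ma O$. Its eigenvectors form a Haar orthogonal matrix, independent of the eigenphases. One has $\EE|\tr\ma U^n|^2\le2M$ for $n\ge1$. As $M\to\infty$, the unfolded eigenphases converge to the GOE bulk process, which is stationary and ergodic.

\stm{Lemma 1.} {\em Let $\ma T(x)$, $0\le x\le\ell$, be an analytic path of symmetric unitary matrices of size $M\ge2$ with $\ma T(0)=1$. Assume that $\ma Q=-i\ma T^*\ma T'\ge0$ and $\int\|\ma Q\|\,dx\le1$, and put $y=M^{-1}\int\tr\ma Q\,dx$. For $\ma C$ in the COE, let $Z$ count the passages of eigenvalues of $\ma C\ma T(x)$ through $1$, and let $Z_0$ count the eigenphases of $\ma C$ in $[-y,0)$. Then
\[
\EE(Z-Z_0)^2\le c\Big(\int\|\ma Q\|\,dx\int\tr\ma Q\,dx\Big)^{1/2}
\]
with an absolute constant $c$.}

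\pf
Since $\|\ma T(x)-1\|\le1$ along the path, $\ma T(\ell)=e^{i\ma Y}$ with $\ma Y$ real symmetric, $\tr\ma Y=My$ and
\[
\hs{\ma Y}\le\frac\pi3\int\hs{\ma Q}\,dx\le\frac\pi3\Big(\int\|\ma Q\|\,dx\int\tr\ma Q\,dx\Big)^{1/2}.
\]
For a unitary $\ma U$ with eigenphases $\varphi_j\in(0,2\pi)$, put
\[
h(\ma U)=\im\tr\log(1-\ma U)=\tfrac12\sum_j(\varphi_j-\pi).
\]
The eigenphases of $\ma C\ma T(x)$ are nondecreasing in $x$, and their total advance is $My$. Hence, almost surely, $My=2h(\ma Ce^{i\ma Y})-2h(\ma C)+2\pi Z$. The same identity holds with $e^{iy}$ and $Z_0$ in place of $e^{i\ma Y}$ and $Z$. Put $\ma Y_0=\ma Y-y$ and $\ma U_s=e^{iy}e^{is\ma Y_0/2}\ma Ce^{is\ma Y_0/2}$. Each $\ma U_s$ is a COE matrix, and
\[
\pi(Z_0-Z)=h(\ma U_1)-h(\ma U_0).
\]

For $0<z<1$ let $h_z(\ma U)=\im\tr\log(1-z\ma U)$. Traces of different powers of a COE matrix are uncorrelated, so
\[
\EE|h(\ma U_s)-h_z(\ma U_s)|^2\le2M\sum_{n\ge1}\frac{(1-z^n)^2}{n^2}\le cM(1-z).
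\]
Next, $\frac{d}{ds}h_z(\ma U_s)=-\operatorname{Re}\tr(\ma Y_0\ma X)$, where $\ma X=z\ma U_s(1-z\ma U_s)^{-1}$ satisfies $\EE\hs{\ma X}^2\le M/(1-z)$. Traceless symmetric matrices form an irreducible representation of the orthogonal group, of dimension $(M-1)(M+2)/2$. Averaging over the eigenvectors of $\ma U_s$ with Schur's orthogonality relations gives
\[
\EE|\tr\ma Y_0\ma X|^2\le\frac{2\hs{\ma Y_0}^2\,\EE\hs{\ma X}^2}{(M-1)(M+2)}\le\frac{c\hs{\ma Y}^2}{M(1-z)} .
\]
Integrate over $s\in[0,1]$ and choose $M(1-z)=\hs{\ma Y}$.
\qed

Now let $B$ be a real self-adjoint operator, bounded below and with Hilbert-Schmidt resolvent. Let $V$ be a real linear map from $\mathbb C^M$ into its Hilbert space. We compare the closed system $B+V\ma KV^*$ with the {\em open} system $B-iVV^*$, whose resolvent is $G(z)=(B-iVV^*-z)^{-1}$. For $\eta>0$ define
\begin{equation}
n(\lambda)=\frac1\pi\tr\im G(\lambda+i\eta),\qquad
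u(\lambda)=\frac\eta\pi\hs{G(\lambda+i\eta)}^2 .
\label{eq:nu}
\end{equation}
Here $n$ is the smoothed density of states, and $u$ measures the density of the states that survive for a time $1/\eta$. Write $L_\eta(x)=\eta/[\pi(x^2+\eta^2)]$, and write $\langle\cdot\rangle$ for the average over $\lambda$ in an interval $I$.

\stm{Proposition.} {\em Consider a sequence of data $(B,V,I,\eta)$ with $\eta\to\infty$ and $\eta/|I|\to0$. Suppose that for some constant $\rho>0$
\begin{equation}
\langle|n-\rho|\rangle\to0,\qquad\langle u\rangle\to0 .
\label{eq:crit}
\end{equation}
Let $\ma K$ be Lorentzian. Then, for $\lambda$ outside a subset of $I$ of vanishing relative measure, the spectrum of $B+V\ma KV^*-\lambda$ converges in law to the GOE bulk process of density $\rho$.}

\pf
We may assume that $B$ is a finite matrix. Indeed, for fixed data, compression to sufficiently many eigenvectors of $B$ changes $n$, $u$ and the eigenvalues near $I$ arbitrarily little.

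Call an eigenvector of $B$ {\em dark} if $V^*$ annihilates it. The dark vectors span a common reducing subspace of all our operators. Each dark level $\lambda_\alpha$ contributes $L_\eta(\lambda-\lambda_\alpha)$ to both $n$ and $u$. By (\ref{eq:crit}) there are $o(|I|)$ dark levels in $I$, and their total contribution to $n$ and $u$ has vanishing mean. We may therefore remove them. Then $G$ has poles only in the open lower half plane.

Put $F(z)=G(z)V$ and $\ma T(z)=1+2iV^*G(z)V$. The matrix $\ma T$ is the Cayley transform of the {\em reactance matrix} $V^*(B-z)^{-1}V$. From
\[
\im G=G^*(VV^*+\im z)G=G(VV^*+\im z)G^*
\]
we obtain
\begin{equation}
1-\ma T^*\ma T=4(\im z)F^*F,\qquad \tr\im G=\hs F^2+(\im z)\hs G^2 .
\label{eq:ward}
\end{equation}
For real $\lambda$ the matrix $\ma T$ is therefore unitary, and it is symmetric. Also $\ma T^*V^*G=V^*G^*$ and $\ma T'=2iV^*G^2V$, so that
\[
\ma Q=-i\ma T^*\ma T'=2F^*F\ge0 .
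\]
We have $B+V\ma KV^*-\lambda=G^{-1}+V(\ma K+i)V^*$ and
\[
1+(\ma K+i)V^*GV=\frac{i-\ma K}{2i}\,(1-\ma C\ma T).
\]
The levels of the closed system are thus the points where $\ma C\ma T(\lambda)$ has eigenvalue $1$, with the same multiplicities.

The key step is to pass from the complex energy $\lambda+i\eta$ to real energies. Both $F$ and $\tr\im G$ are Poisson integrals of their boundary values, and $\tr\im G=\hs F^2$ on the real axis. Expanding the square and using (\ref{eq:ward}),
\begin{equation}
\begin{split}
\int L_\eta(\lambda-\lambda')\,\hs{F(\lambda')-F(\lambda+i\eta)}^2\,d\lambda'
&=\pi n(\lambda)-\hs{F(\lambda+i\eta)}^2\\
&=\pi u(\lambda).
\end{split}
\label{eq:var}
\end{equation}
Also by (\ref{eq:ward}), $\|F(\lambda+i\eta)\|^2\le1/(4\eta)$ and $\hs{F(\lambda+i\eta)}^2=\pi(n-u)$. Average (\ref{eq:var}) over $\lambda\in I$. The resulting density of $\lambda'$ is eventually at least $1/(3|I|)$ on $I$. Hence (\ref{eq:crit}) and the Cauchy-Schwarz inequality give, {\em on the real axis},
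\[
\langle\|\ma Q\|\rangle\to0,\qquad\langle|\tr\ma Q-2\pi\rho|\rangle\to0 .
\]
In particular $M\to\infty$. For fixed $\ell$, and for $\lambda$ outside a set of vanishing relative measure, the integrals of $\|\ma Q\|$ and $|\tr\ma Q-2\pi\rho|$ over $[\lambda-\ell,\lambda+\ell]$ tend to zero.

Write $\ma T(\lambda-\ell)=\ma O^T\ma O$ with $\ma O$ unitary. Replace $\ma C$ by the COE matrix $\ma O\ma C\ma O^T$ and $\ma T$ by $(\ma O^T)^{-1}\ma T\ma O^{-1}$, so that the path starts at $1$. Fix finitely many $x\in(0,2\ell]$. By Lemma 1, with probability tending to one, the number of levels in each interval $(\lambda-\ell,\lambda-\ell+x]$ equals the number of eigenphases of this one COE matrix in $[-y,0)$, where $My/2\pi\to\rho x$. The COE limit completes the proof.
\qed

We now apply the criterion to the mushroom. Put $k=1/\hbar$ and $I=[k^2,2k^2]$, and write
\[
\hbar^{-2}\hat H=H_1+V\ma KV^*,\qquad H_1=-\Delta+kq,\qquad Ve_n=\sqrt k\,\chi\phi_n ,
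\]
where $e_n$ is the standard basis of $\mathbb C^M$. Then $VV^*=k\chi\Lambda\chi$, where $\Lambda$ projects onto $\phi_1,\dots,\phi_M$.

We first split off the regular levels, using quasimodes as in \cite{Go}. In the half disc alone, the Dirichlet problem for $-\Delta+kq$ separates, with angular quantum number $m\ge1$. Fix a small $\delta>0$. Call an eigenvalue $\lambda$ of this problem {\em regular} if
\[
k^2/2\le\lambda\le3k^2,\qquad\mu=m/\sqrt\lambda\in J=[a+\delta,1-\delta].
\]
The radial equation has one simple turning point, at $r=\mu+O(1/k)$. The uniform WKB expansion \cite[Ch.~11]{Ol} gives the quantization rule
\begin{equation}
\theta_m(\lambda)-X(\mu)+k^{-1}w(\mu,\lambda/k^2;q)+O(k^{-2})\in\pi\mathbb Z ,
\label{eq:wkb}
\end{equation}
where $w$ is smooth in its first two arguments and
\[
\theta_m(\lambda)=\sqrt{\lambda-m^2}-m\arccos\frac m{\sqrt\lambda}+\frac\pi4,\qquad
X(\mu)=\frac k{2\sqrt\lambda}\int_\mu^1\frac{q(r)\,r\,dr}{\sqrt{r^2-\mu^2}} .
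\]
Note that $\partial_\lambda\theta_m=s(\mu):=\sqrt{1-\mu^2}/(2\sqrt\lambda)$ and $\partial_m^2\theta_m=(\lambda-m^2)^{-1/2}\asymp1/k$.

The normalized regular eigenfunctions and their gradients are $O(e^{-ck})$ in the forbidden region $r\le a+\delta/2$. Multiply them by a radial cutoff which vanishes for $r\le a$ and equals $1$ for $r\ge a+\delta/2$. This gives $O(k^2)$ quasimodes of $H_1$, orthonormal and accurate up to $O(e^{-ck})$, which vanish in the stem. Let $\Pi$ project onto their span, and let $B$ be the compression of $H_1$ to the range of $1-\Pi$. Since $\Pi V=0$,
\begin{equation}
\hbar^{-2}\hat H=\Pi H_1\Pi\ \oplus\ (B+V\ma KV^*)+O(k^{-\infty})
\label{eq:split}
\end{equation}
in operator norm, uniformly in $\ma K$. The eigenvalues of the first block are the regular levels $\lambda_\alpha$, up to $O(k^{-\infty})$. Put
\[
\nu_\delta=\frac1{2\pi}\int_J\sqrt{1-\mu^2}\,d\mu .
\]
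By (\ref{eq:rho}), $\nu_\delta\to\nu\rho_1$ as $\delta\to0$. The idea of obtaining Poisson statistics from a random action function, used in the next lemma, is due to Sinai and Major \cite{Si,Ma}.

\stm{Lemma 2.} {\em Fix $\delta$ and let $k\to\infty$.

(i) For fixed $q$ and $\eta=\varepsilon k$ with fixed $\varepsilon>0$, the function $n_{\rm reg}(\lambda)=\sum_\alpha L_\eta(\lambda-\lambda_\alpha)$ tends to $\nu_\delta$ uniformly on $I$.

(ii) For random $q$ and any sequence $\lambda\in I$, the points $\lambda_\alpha-\lambda$ converge in law to the Poisson process of density $\nu_\delta$.}

\pf
Take any sequence $\lambda\in I$. We may assume that $\lambda/k^2$ converges. Put $\mu_m=m/\sqrt\lambda$. For each integer $j\ne0$, van der Corput's second derivative test \cite[Thm.~2.2]{GK} gives $\sum e^{2ij\theta_m}=O(\sqrt k)$, where $\mu_m$ runs over any subinterval of $J$. Thus
\begin{equation}
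(\mu_m,\ \theta_m\bmod\pi)\ \mbox{ equidistributes in }\ J\times\mathbb R/\pi\mathbb Z .
\label{eq:equi}
\end{equation}
By (\ref{eq:wkb}) and (\ref{eq:equi}), the number of regular levels in $[\lambda+x_1k,\lambda+x_2k]$ is
\[
(x_2-x_1)k\sum_m s(\mu_m)/\pi+o(k)=(x_2-x_1)k\nu_\delta+o(k).
\]
Every interval of length $k$ contains $O(k)$ regular levels, which controls the tails of $L_\eta$. This proves (i).

For (ii), consider the points $(\mu_m,x)\in J\times\mathbb R$ with
\begin{equation}
\theta_m(\lambda)+x\,s(\mu_m)-X(\mu_m)\in\pi\mathbb Z .
\label{eq:lin}
\end{equation}
We show that they converge to the Poisson process of intensity $(2\pi)^{-1}\sqrt{1-\mu^2}\,d\mu\,dx$, even conditionally on any finite set $\xi_0,\dots,\xi_{j_0}$. The limit is then independent of $q$. By (\ref{eq:wkb}), the true positions $\lambda_\alpha-\lambda$ differ from $x$ by a continuous function of $\mu$ determined by $q$, plus $o(1)$. Such an independent shift preserves the Poisson law, so (ii) will follow.

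Let $J_1,\dots,J_l\subset J$ be disjoint closed intervals and let $\mu_i,\mu_i'\in J_i$. We claim that the conditional covariance of the Gaussian vector
\begin{equation}
\Big(X(\mu_i),\ \frac{X(\mu_i')-X(\mu_i)}{\mu_i'-\mu_i}\Big)_{i=1}^l
\label{eq:vec}
\end{equation}
is nondegenerate, where a derivative is understood if $\mu_i'=\mu_i$. A linear combination of its entries is the value at $q$ of a distribution supported in $[a+\delta,1]$. If its conditional variance is zero, this distribution annihilates $e^{-1/(r-a)}r^j$ for all $j>j_0$. It then vanishes, because polynomials are dense. On $(1-\delta,1)$ it is a combination of the functions $r/\sqrt{r^2-\mu^2}$ and their $\mu$-derivatives. These are linearly independent, since their analytic continuations have different singularities. The claim follows. By compactness, the density of (\ref{eq:vec}) at a point $v$ is at most $ce^{-c'|v|^2}$, uniformly in $\mu_i,\mu_i'$.

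Let $N_i$ count the points (\ref{eq:lin}) in $J_i\times A_i$, with $A_i$ a bounded interval. For large $k$ each $m$ contributes at most one such point. The probability that given $m_1,\dots,m_l$ all contribute is $\prod_i|A_i|s(\mu_{m_i})$ times $p(\theta_{m_1},\dots,\theta_{m_l})+o(1)$. Here $p$ is the density of $(X(\mu_{m_i})\bmod\pi)_i$, which is continuous in all its variables and has mean $\pi^{-l}$ over the torus. By (\ref{eq:equi}),
\begin{equation}
\EE\prod_iN_i\to\prod_i\frac{|A_i|}{2\pi}\int_{J_i}\sqrt{1-\mu^2}\,d\mu .
\label{eq:mom}
\end{equation}

Next suppose that both $m$ and $m+d$ contribute a point with $x$ in a fixed bounded interval. This confines $X(\mu_m)$ to intervals of length $O(1/k)$, and the divided difference to intervals of length $O(1/d)$. The probability is at most
\begin{equation}
\frac c{kd}\sum_{j\in\mathbb Z}\exp\Big(-c'\frac{k^2}{d^2}\,(\theta_{m+d}-\theta_m-\pi j)^2\Big).
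\label{eq:pair}
\end{equation}
As a function of $m$, the difference $\theta_{m+d}-\theta_m$ increases in steps $\asymp d/k$ over a range $O(d)$. So the double sum of the exponentials over $m$ and $j$ is $O(d)$, and (\ref{eq:pair}) sums over $m$ to $O(1/k)$. Summing over $d$, the expected number of pairs with $|\mu-\mu'|\le\gamma$ is $O(\gamma)$. The Gaussian bound for (\ref{eq:vec}) factorizes over $i$, so the same calculation gives $\EE\prod_iN_i^2=O(1)$.

The processes are therefore tight, the moments (\ref{eq:mom}) pass to any limit, and the points of a limit have distinct $\mu$ almost surely. Hence (\ref{eq:mom}) determines all factorial moment measures of the limit. They are those of the stated Poisson process, and they determine its law.
\qed

We turn to the irregular levels. Let $\tilde n$ and $\tilde u$ be the functions (\ref{eq:nu}) with the whole operator $H_1$ in place of $B$.

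\stm{Lemma 3.} {\em Fix $q$ and $\varepsilon>0$, and put $\eta=\varepsilon k$. As $k\to\infty$,
\[
\langle|\tilde n-\nu|\rangle\to0,\qquad\limsup\,\langle\tilde u\rangle\le\nu\rho_1+\omega(\varepsilon),
\]
where $\omega$ does not depend on $q$ and $\omega(\varepsilon)\to0$ as $\varepsilon\to0$.}

\pf
We first replace the open system by the damped billiard $D=-\Delta+kq-ik\chi^2$. Let $R=(D-\lambda-i\eta)^{-1}$ with $\lambda\in I$. Then $\|R\|\le1/\eta$ and $\|\nabla R\|=O(1)$, so $\|(-\Delta-\lambda)\chi R\|=O(1)$. The stem eigenvalues $\kappa$ omitted from $\Lambda$ exceed $4k^2$. Hence
\[
\hs{(1-\Lambda)\chi R}^2\le c\sum_{\kappa>4k^2}(\kappa-\lambda)^{-2}=O(k^{-2}).
\]
By the resolvent identity, $R$ differs from $(H_1-iVV^*-\lambda-i\eta)^{-1}$ by $O(1/k)$ in Hilbert-Schmidt norm. Since $\tr\im R=\hs{(k\chi^2+\eta)^{1/2}R}^2$, and similarly for the other resolvent, using $R$ changes $\sqrt{\tilde n}$ and $\sqrt{\tilde u}$ by $O(k^{-1/2})$. From now on we define $\tilde n$ and $\tilde u$ through $R$.

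Take $f\in C_c^\infty(1/2,3)$ with $0\le f\le1$ and $f=1$ near $[1,2]$, and put $\hat f=f(-\Delta/k^2)$. Comparison with the resolvent of $-\Delta$ gives $\hs{R(1-\hat f)}=O(1/k)$. So we may also replace $R$ by $R\hat f$ in these Hilbert-Schmidt norms. Since $\int_{\mathbb R}\im R\,d\lambda=\pi$, Weyl's law gives
\[
\limsup\,\langle\tilde n\rangle\le\lim k^{-2}\hs{\hat f}^2=\nu\int f^2 .
\]
Letting $f$ approach the indicator function of $[1,2]$, we obtain
\begin{equation}
\limsup\,\langle\tilde n\rangle\le\nu .
\label{eq:upper}
\end{equation}

Let $U(t)=e^{-itD/k}$ for $t\ge0$, and $U(-t)=U(t)^*$. Let $\Phi_t$ be the billiard flow of the Hamiltonian $|p|^2$. For a real symbol $g\in C_c^\infty(T^*\Omega\setminus0)$, let $\Op(g)$ be its semiclassical quantization, supported in the interior. Because $U$ is a contraction semigroup, Bochner's theorem gives a positive measure $m_g$ with
\[
\tr\Op(g)^*U(t)\Op(g)=\int e^{-it\lambda'/k}\,dm_g(\lambda').
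\]
Then $\pi^{-1}\tr\Op(g)^*(\im R)\Op(g)=(L_\eta*m_g)(\lambda)$. We use three standard semiclassical facts, in which $d\Gamma=(2\pi)^{-2}\,dx\,dy\,d^2p$.

\smallskip
(A) {\em Local Weyl law.} $k^{-2}\hs{\hat f-\Op(g)}^2\to\int|f(|p|^2)-g|^2\,d\Gamma$.

\smallskip
(B) {\em Propagation along rays.} Suppose that during $[0,t_1]$ the orbits from $\supp g$ meet the boundary only transversally and at smooth points. Then, for $0\le t\le t_1$,
\[
k^{-2}\hs{U(t)\Op(g)}^2\to\int g^2\exp\Big(-2\int_0^t\chi^2\circ\Phi_s\,ds\Big)d\Gamma .
\]
Moreover $\tr\Op(g)^*U(t)\Op(g)=O(k^{-\infty})$, uniformly on closed sets of times in $[0,t_1]$ for which $\Phi_t(\supp g)\cap\supp g=\emptyset$.

\smallskip
(C) {\em Short times.} Let $\varphi_k(x)=k^{-1}\varphi(x/k)$, where $\int\varphi=1$ and the Fourier transform of $\varphi$ is smooth and supported in a time interval around $0$ during which orbits from $\supp g$ stay away from the boundary. Then, uniformly on $I$,
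\[
(\varphi_k*m_g)(\lambda)=\int g^2\,\delta(|p|^2-\lambda/k^2)\,d\Gamma+o(1).
\]

For (A) and the reflected ray construction behind (B), see \cite{ZZ} and \cite[Sec.~2 and App.~A]{DZ}. The term $k(q-i\chi^2)$ is subprincipal and enters only the transport equation, which produces the exponential in (B); compare \cite[Prop.~2.1]{Ro}. Corners play no role, since the ray parametrix vanishes near them and $U(t)$ is a contraction. Fact (C) is the usual stationary phase evaluation of the interior parametrix \cite{DG}. The hypothesis of (B) holds on an open set of initial points of full measure \cite{ZZ}.

To bound $\tilde u$, write $R=(i/k)\int_0^\infty e^{it\lambda/k-\varepsilon t}U(t)\,dt$. Plancherel's theorem gives
\[
\frac1{k^2}\int_{\mathbb R}\frac\eta\pi\hs{R\hat f}^2\,d\lambda=2\varepsilon\int_0^\infty e^{-2\varepsilon t}\,k^{-2}\hs{U(t)\hat f}^2\,dt .
\]
For each $t$, use (A) to approximate $\hat f$ by an operator $\Op(g)$ to which (B) applies. Dominated convergence, followed by the same limit in $f$ as before, yields
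\[
\limsup\,\langle\tilde u\rangle\le\int_{1\le|p|^2\le2}\Big[2\varepsilon\int_0^\infty\exp\Big(-2\varepsilon t-2\int_0^t\chi^2\circ\Phi_s\,ds\Big)dt\Big]d\Gamma .
\]
The bracket is at most $1$. By ergodicity, $\int_0^\infty\chi^2\circ\Phi_s\,ds=\infty$ almost everywhere on the chaotic component, so there the bracket tends to $0$ with $\varepsilon$. The tori have measure $\nu\rho_1$ in this energy range. This proves the second assertion.

For the first assertion we bound $\tilde n$ from below, following the non-periodicity argument of Duistermaat and Guillemin \cite{DG}. Fix $\gamma>0$. Choose a real $\varphi$ with $\int\varphi=1$ and $\int|\varphi-L_\varepsilon|<\gamma$, whose Fourier transform is smooth and supported in some interval $(-t_1,t_1)$.

Periodic orbits have measure zero. On the chaotic component this follows from ergodicity, and on the tori they require a rational rotation number. So there is a compact set of interior, non-periodic points satisfying the hypothesis of (B) that fills the shell $1\le|p|^2\le2$ up to measure $\gamma$. Choose $t_0>0$ so that its orbits stay away from the boundary for $|t|\le2t_0$. Cover it by finitely many symbols $g_i$, supported in $1/2<|p|^2<3$, with $\sum g_i^2\le1$ everywhere and $\sum g_i^2=1$ on the compact set. Their supports can be taken so small that they retain these properties and $\Phi_t(\supp g_i)\cap\supp g_i=\emptyset$ for $t_0\le t\le t_1$.

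The G\aa rding inequality gives $\sum_i\Op(g_i)\Op(g_i)^*\le1+O(1/k)$. Since $\im R\ge0$,
\[
(1+O(1/k))\,\tilde n\ \ge\ \sum_iL_\eta*m_{g_i}.
\]
The measures $m_{g_i}$ have total mass at most $ck^2$ for large $k$, with $c$ independent of $\gamma$. Replacing $L_\eta$ by $\varphi_k$ thus causes an error of mean absolute value $O(\gamma)$. By (B), the times $t_0\le|t|\le t_1$ do not contribute to $\varphi_k*m_{g_i}$. By (C), the sum of what remains is within $O(\gamma)+o(1)$ of $\nu$ in the mean. As $\gamma$ is arbitrary, $\langle(\nu-\tilde n)_+\rangle\to0$. Together with (\ref{eq:upper}), this gives $\langle|\tilde n-\nu|\rangle\to0$.
\qed

\noindent{\em Proof of the theorem.}
Let $n$ and $u$ be the functions (\ref{eq:nu}) for the block $B$ in (\ref{eq:split}), with $\eta=\varepsilon k$. The regular block is not damped, so
\[
\tilde n=n+n_{\rm reg}+o(1),\qquad\tilde u=u+n_{\rm reg}+o(1).
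\]
By Lemmas 2(i) and 3, for almost every $q$,
\[
\limsup\,\langle|n-\nu\rho_2|\rangle\le\nu\rho_1-\nu_\delta,\qquad
\limsup\,\langle u\rangle\le\nu\rho_1-\nu_\delta+\omega(\varepsilon).
\]
Let $\delta$ and $\varepsilon$ tend to zero sufficiently slowly with $k$. Then (\ref{eq:crit}) holds with $\rho=\nu\rho_2$, in probability over $q$. Lemma 2(ii) remains true for $\lambda$ uniform in $I$, with density $\nu\rho_1$.

Condition on $q$ and $\lambda$. The regular levels are then fixed. By the Proposition, the conditional law of the remaining levels, measured from $\lambda$, tends in probability to the GOE process of density $\nu\rho_2$. This limit does not depend on the conditioning, so the two sequences are asymptotically {\em independent}. With (\ref{eq:split}), this proves the last statement of the theorem. The limit process has gap probability (\ref{eq:BR}). It is ergodic, being the union of a mixing process and an independent ergodic one.

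It remains to pass to a single realization. Let $E_k(S)$ be the fraction of those $\lambda\in I$ for which $[\lambda,\lambda+S/\nu]$ contains no level. Up to $O(\ell/k^2)$, it is the mean over $\lambda\in I$ of the same fraction computed in $[\lambda,\lambda+\ell]$. For fixed $\ell$, this local fraction converges in law to the corresponding fraction for the limit process. The latter tends to $E^{\rm BR}(S)$ in $L^1$ as $\ell\to\infty$, by the ergodic theorem. Hence $E_k(S)\to E^{\rm BR}(S)$ in probability.

On average, $\ma K$ has at most $M/\sqrt k=O(k^{3/2})$ eigenvalues of modulus greater than $\sqrt k$. So $\hbar^{-2}\hat H$ differs from $-\Delta$ by an operator of norm $o(k^2)$ plus an operator of rank $o(k^2)$, in probability. By the min-max principle, Weyl's law persists. Thus $N=\nu k^2(1+o(1))$, and the empty intervals at the two ends of $I$ have length $o(k^2)$. Therefore
\[
\frac1{N-1}\sum_j(S_j-S)_+=E_k(S)+o(1)\to E^{\rm BR}(S)\quad\mbox{in probability}.
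\]
The left side is convex in $S$, with right derivative $W_\hbar(S)-1$, and the limit is continuously differentiable. So the derivatives converge. The convergence is uniform because $1+dE^{\rm BR}/dS$ is a continuous distribution function.
\qed

To conclude, the Berry-Robnik formula, demonstrated numerically in \cite{P95}, holds as a limit theorem in an autonomous 2-dim system with arbitrarily weak noise. Its parameter is the classical regular volume, with nothing fitted. In particular the limiting density has $P(0)=1-\rho_2^2>0$, so no Brody law with a positive exponent survives in this system. Noise confined to an arbitrarily small region gives GOE statistics to the whole chaotic component, because almost every chaotic orbit visits that region. The randomness of $q$ was needed only for Lemma 2(ii). For $q=0$ the irregular levels are still GOE with weight $\rho_2$, whatever the statistics of the Bessel zeros that form the regular sequence.

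The proof does need the noise, and the last term of (\ref{eq:H}) is nonlocal within $\supp\chi$. We have not proved (\ref{eq:BR}) for the bare mushroom or for the semiseparable oscillator; that would require the conjectures of \cite{BT,BGS} for an individual system. The argument also gives no rate of convergence, so it does not locate the end of the Brody-like regime.

\end{document}
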